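\documentclass[11pt, a4paper, twoside]{amsart}
\usepackage{amsmath, amsthm, amssymb, stmaryrd}
\usepackage[utf8]{inputenc}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}[defi]{Remark}
\newtheorem{exam}[defi]{Example}
\theoremstyle{plain}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem*{theono}{Theorem}
\newtheorem*{conjno}{Atiyah conjecture for pro-$p$-groups}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Lres}{L_{res}}
\newcommand{\That}{\widehat{T}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
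\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{The Atiyah conjecture for mild pro-$p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Mild pro-$p$-groups, Atiyah conjecture, completed group algebras, coherence, one-relator pro-$p$-groups}

\begin{abstract}
For a torsion-free $p$-adic analytic pro-$p$-group $G$, the coinvariants of a finitely generated $\F_p\llbracket G\rrbracket$-module under open subgroups grow like an integer multiple of the index. The pro-$p$ Atiyah conjecture predicts the same for every torsion-free pro-$p$-group. We prove it for all mild pro-$p$-groups and their closed subgroups. This includes the mild Galois groups of maximal tamely ramified $p$-extensions, which are expected to have no infinite analytic quotient. The proof rests on a valuation of $\F_p\llbracket G\rrbracket$ whose graded ring is finite over a central polynomial ring. We deduce that mild one-relator pro-$p$-groups are coherent and that their completed group algebras are Sylvester domains. This applies whenever the initial form of the relator is not a $p$-th power.
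\end{abstract}

\maketitle

\section{Statement of results}

A pro-$p$-group is \emph{mild} if it has a finite presentation in which the initial forms of the relators are strongly free. J.\ Labute \cite{La2} used this notion to find tame Galois groups $G_S(p)$ of cohomological dimension $2$, and A.\ Schmidt \cite{Sch} showed that such groups abound over every number field. J.\ Gärtner \cite{Ga} developed the theory for weighted Zassenhaus filtrations, where the initial forms need not be Lie polynomials, and detected mildness by higher Massey products. We use the word mild in this general sense. Recent arithmetic examples, including $p$-class tower groups, can be found in \cite{FHL} and \cite{Vo}.

Mildness determines the cohomological dimension of $G$ and the graded ring of the completed group algebra $\Omega_G=\F_p\llbracket G\rrbracket$. Questions about a tower of number fields with group $G$, or about the subgroups of $G$, are questions about arbitrary $\Omega_G$-modules, and here much less is known. The basic invariant of a finitely generated compact $\Omega_G$-module $E$ is
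\[
\dim_G E=\lim_U \frac{\dim_{\F_p}E_U}{(G:U)},
\]
where $U$ runs through the open normal subgroups of $G$ and $E_U$ is the module of coinvariants. By Nakayama's lemma the quotients decrease with $U$, so the limit exists and is an infimum. A priori it is only a real number. The following is the torsion-free case of \cite{JZ}, Conj.\ 11.1.

\begin{conjno}
If $G$ is torsion-free, then $\dim_G E$ is an integer for every finitely presented $\Omega_G$-module $E$.
\end{conjno}

For $p$-adic analytic groups this goes back to M.\ Harris \cite{Ha}, see also \cite{FL} and \cite{BLLS}. It follows for groups which are residually torsion-free analytic (\cite{JSh}, Cor.\ 5.5), and approximation by analytic quotients also underlies the recent work \cite{FN}. A.\ Jaikin-Zapirain and H.\ Souza \cite{JSo} settled the case of finitely generated virtually free-by-$\Z_p$ groups. None of these results is known to apply to an infinite tame group $G_S(p)$. By class field theory no open subgroup of it maps onto $\Z_p$, and by the Fontaine--Mazur conjecture it should have no infinite analytic quotient at all.

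Our main result is the following

\begin{theono}[Th.\ \ref{main}]
Let $p$ be any prime number, $G$ a mild pro-$p$-group and $H\subseteq G$ a closed subgroup. Then $\dim_H E$ is an integer for every finitely generated compact $\Omega_H$-module $E$.
\end{theono}

Cohomological dimension $2$ plays no role here. We only use that the restricted Lie algebra $\gr^\tau G$ of some weighted Zassenhaus filtration is finitely presented and has no nilpotent elements over $\Fbar$. Without the second condition we still obtain rational values with bounded denominators. In arithmetic terms, the theorem gives a growth formula of Iwasawa type in towers which are far from being analytic:

\begin{theono}[Cor.\ \ref{arith}]
Let $k$ be a number field and $k_\infty|k$ a finitely ramified Galois extension whose group is a mild pro-$p$-group. As $k'$ runs through the finite Galois subextensions, the $p$-rank of the class group of $k'$ equals $(\mu+o(1))[k':k]$ for some integer $\mu\ge0$.
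\end{theono}

The proofs in the analytic case depend on $\Omega_G$ being Noetherian. For a mild group, $\Omega_G$ is in general not Noetherian and its Zassenhaus graded ring has exponential growth. The Lie algebra $\gr^\tau G$ does have many well-behaved nilpotent quotients, but they need not come from quotients of $G$. Our observation is that they nevertheless appear in the graded ring of a different filtration.

\begin{theono}[Th.\ \ref{structure}, Cor.\ \ref{skew}]
Let $G$ be a mild pro-$p$-group. Then the topology of $\Omega_G$ is defined by a valuation whose graded ring is a polynomial ring $A[y_1,y_2,\ldots]$ in at most countably many central variables. Here $A$ is a domain which is free of finite rank over a central polynomial ring. In particular, $\Omega_G$ embeds into a valued skew field.
\end{theono}

Thus a mild group behaves like an analytic group of infinite dimension. The device of perturbing a filtration in order to make its graded ring more commutative comes from M.\ Lazard's theory of $p$-valued groups \cite{Laz}, and valuations built from the Poincaré--Birkhoff--Witt filtration are the basis of the embedding theorems of P.\ M.\ Cohn and A.\ I.\ Lichtman (\cite{Co}, \cite{Li}). What has to be proved in our situation is that the higher order terms of the relators, over which we have no control, do not create new relations in the perturbed graded ring.

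We apply this to \emph{one-relator pro-$p$-groups}. Discrete one-relator groups are coherent by a theorem of Jaikin-Zapirain and M.\ Linton \cite{JL}, which confirmed a conjecture of Baumslag. The Magnus hierarchy, on which the discrete theory is built, is not available for pro-$p$-groups. We obtain the following pro-$p$ analog.

\begin{theono}[Th.\ \ref{coherent}, Th.\ \ref{nonpower}]
Let $G=F/(r)$ be a one-relator pro-$p$-group. Assume that for some weighted Zassenhaus filtration the initial form of $r$ is not a $p$-th power. Then $G$ is mild and the following holds:
\begin{itemize}
\item[\rm (i)] $\Omega_G$ is a coherent Sylvester domain.
\item[\rm (ii)] Every closed subgroup of $G$ with $n\ge1$ generators has a presentation with at most $n-1$ relations. In particular, $G$ is coherent.
\end{itemize}
\end{theono}

The hypothesis holds, for instance, if the Zassenhaus invariant of $G$ is prime to $p$. Mildness was known when the initial form is a Lie polynomial (\cite{La1}, \cite{Ga}, Th.\ 5.9), and (i) was known for virtually free-by-$\Z_p$ groups \cite{JSo}. Serre and Gildenhuys \cite{Gi} asked whether a one-relator pro-$p$-group with $\cd G>2$ can always be defined by a $p$-th power, cf.\ \cite{Mi} for a recent account. We do \emph{not} settle this question. The theorem shows that the relator of such a group is a $p$-th power up to terms of higher degree, which was proved in \cite{Ga}, Prop.\ 5.13 for Zassenhaus invariant $p$. Remark \ref{limit} describes relators which our method cannot reach.

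Section 2 fixes notation and introduces the class of admissible groups, which contains the mild groups. The algebra $A$ is studied in section 3. In section 4 we construct the perturbed filtration and compute its graded ring. Section 5 contains the proof of the main theorem and its arithmetic consequences, and section 6 treats one-relator groups.

\section{Weighted Zassenhaus filtrations and admissible pro-$p$-groups}

For a pro-$p$-group $G$ we write $I_G\subset\Omega_G$ for the augmentation ideal and $h^i(G)=\dim_{\F_p}H^i(G,\F_p)$. Let $F$ be the free pro-$p$-group on $x_1,\ldots,x_d$ and let $\tau=(\tau_1,\ldots,\tau_d)$ be positive integers. We grade the free algebra $T=\F_p\langle X_1,\ldots,X_d\rangle$ by $\deg X_i=\tau_i$ and identify its completion $\That$ with $\Omega_F$ via $x_i\mapsto 1+X_i$. The words \emph{degree} and \emph{homogeneous} refer to this grading. The \emph{initial form} of $0\neq f\in\That$ is its homogeneous component of lowest degree, and that of $1\ne g\in F$ is the initial form of $g-1$. The subgroup $F_{(\tau,n)}$ consists of all $g$ such that $g-1$ has no terms of degree $<n$.

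Let $L\subseteq \Lres\subseteq T$ be the free Lie algebra and the free restricted Lie algebra on $X_1,\ldots,X_d$. Taking initial forms identifies $\gr^\tau F=\bigoplus_n F_{(\tau,n)}/F_{(\tau,n+1)}$ with $\Lres$ (\cite{Ga}, Prop.\ 5.5). We denote ordinary enveloping algebras by $\mc{U}(\cdot)$ and restricted ones by $u(\cdot)$. The following facts from \cite{Jac}, Ch.\ V will be used over $\F_p$ and over $\Fbar$.
\begin{itemize}
\item[(a)] Fix an ordered homogeneous basis $\mc{E}$ of $L$. The \emph{standard monomials} $e_1\cdots e_l$ with $e_1\le\cdots\le e_l$ in $\mc{E}$ form a basis of $T=\mc{U}(L)=u(\Lres)$, and the powers $e^{p^j}$, $e\in\mc{E}$, $j\ge0$ form a basis of $\Lres$. The same holds for any Lie algebra and the restricted subalgebra which it generates in its enveloping algebra.
\item[(b)] If $\mf{g}$ is a restricted Lie algebra with an ordered basis, the ordered monomials with exponents $<p$ form a basis of $u(\mf{g})$. In particular, $u(\mf{g})$ is free over $u(\mf{h})$ for every restricted subalgebra $\mf{h}$.
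\item[(c)] We have $\ad(a^p)=\ad(a)^p$, and $(a+b)^p-a^p-b^p$ is a sum of iterated commutators of $a$ and $b$.
\end{itemize}
By (a) and (c) we have $[\Lres,\Lres]\subseteq L$, and $w\mapsto w^p$ induces an additive bijection $\Lres\to\Lres/L$. In other words,
\begin{equation}\label{unique}
\text{each element of $\Lres$ is of the form $w^p+s$ for unique $w\in\Lres$, $s\in L$.}
\end{equation}

\begin{lemm}\label{ideal}
Let $\mf{r}$ be the restricted ideal of $\Lres$ generated by a family of homogeneous elements $\rho_i$, and let $\mf{s}$ be the span of the elements
\[
\ad(X_{j_1})\cdots\ad(X_{j_l})(\rho_i),\quad l\ge0 .
\]
Then every homogeneous element of $\mf{r}$ is of the form $w^p+s$, where $w\in\mf{r}$ and $s\in\mf{s}$ are homogeneous and both summands have the degree of the given element or vanish. The same holds over $\Fbar$.
\end{lemm}
\begin{proof}
The space $\mf{s}$ is stable under all $\ad(X_j)$, hence by (c) under $\ad(\Lres)$. Let $\mf{r}_1$ be the span of the elements $s^{p^j}$ with $s\in\mf{s}$ homogeneous and $j\ge0$. Again by (c) we have $[\Lres,\mf{r}_1]\subseteq\mf{s}$, so the $p$-th power map is additive on $\mf{r}_1$ modulo $\mf{s}$. Therefore $\mf{r}_1$ is a restricted ideal, i.e.\ $\mf{r}_1=\mf{r}$. As the ground field is perfect, any linear combination of the $s^{p^j}$ of a given degree is congruent modulo $\mf{s}$ to the $p$-th power of a homogeneous element of $\mf{r}$.
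\end{proof}

Now let $G=F/R$ for a closed normal subgroup $R$. The images $G_{(\tau,n)}$ of the $F_{(\tau,n)}$ define the graded restricted Lie algebra $\gr^\tau G=\Lres/\mf{r}$, where the non-zero homogeneous elements of $\mf{r}$ are the initial forms of the elements of $R\setminus\{1\}$. Let $J$ be the kernel of $\That\to\Omega_G$ and let $\mf{a}\subseteq T$ be the ideal spanned by the initial forms of the elements of $J$. We recall the weighted form of the theorem of Jennings and Quillen \cite{Qu}.

\begin{lemm}\label{quillen}
We have $T/\mf{a}=u(\gr^\tau G)$.
\end{lemm}
\begin{proof}
Put $\mf{g}=\gr^\tau G$. Since $\mf{r}\subseteq\mf{a}$, there are surjections
\[
u(\mf{g})\longrightarrow T/\mf{a}\longrightarrow\gr\F_p[G/G_{(\tau,n)}],
\]
where the group ring carries the quotient filtration. The composite factors through $u(\mf{g}/\mf{g}_{\ge n})$, which by (b) has dimension $(G:G_{(\tau,n)})$. Hence its kernel is generated by $\mf{g}_{\ge n}$, and the first map is injective in degrees $<n$. This holds for all $n$.
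\end{proof}

\begin{defi}\quad
\begin{itemize}
\item[(i)] A restricted Lie algebra $\mf{g}$ over $\F_p$ is \emph{reduced} if $\mf{g}\otimes\Fbar$ contains no element $w\neq0$ with $w^p=0$.
\item[(ii)] A finitely generated pro-$p$-group $G$ is \emph{admissible} if, for some choice of generators and weights, the restricted Lie algebra $\gr^\tau G$ is finitely presented and reduced.
\end{itemize}
\end{defi}

If $\mf{g}$ is graded, it suffices to check (i) for homogeneous $w$, as one sees by passing to the lowest component.

Let $\rho_1,\ldots,\rho_m\in T$ be homogeneous of positive degree, let $\mc{R}$ be the ideal which they generate and let $T^+$ be the augmentation ideal of $T$. The sequence is \emph{strongly free} if its image is a basis of the left $T/\mc{R}$-module $\mc{R}/\mc{R}T^+$ (\cite{Ga}, Prop.\ 2.8). The group $G$ is \emph{mild} if it has a minimal presentation $\langle x_1,\ldots,x_d\mid r_1,\ldots,r_m\rangle$ such that for some $\tau$ the initial forms $\rho_i$ of the $r_i$ are strongly free. In this case $\cd G\le 2$ and $\gr^\tau G=\Lres/(\rho_1,\ldots,\rho_m)$, see \cite{La2} and \cite{Ga}, Th.\ 2.11.

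\begin{prop}\label{mildadm}
Mild pro-$p$-groups are admissible.
\end{prop}
\begin{proof}
We have just recalled that $\mf{g}=\gr^\tau G$ is finitely presented. The exact sequence
\[
0\longrightarrow\mc{R}/\mc{R}T^+\longrightarrow T^+/\mc{R}T^+\longrightarrow T/\mc{R}\longrightarrow\F_p\longrightarrow0
\]
is a free resolution over $T/\mc{R}=u(\mf{g})$. Suppose that $0\ne w\in\mf{g}\otimes\Fbar$ satisfies $w^p=0$. Extending scalars and using (b), we get a free resolution of finite length of the trivial module over $\Fbar[w]/(w^p)$. There is no such resolution.
\end{proof}

\begin{exam}
Uniform pro-$p$-groups are admissible. Indeed, for $\tau=(1,\ldots,1)$ the ring $T/\mf{a}$ is the commutative polynomial ring in $X_1,\ldots,X_d$.
\end{exam}

\section{Nilpotent quotients of restricted Lie algebras}

In this section $\mf{g}=\Lres/\mf{r}$, where $\mf{r}$ is generated by homogeneous elements $\rho_1,\ldots,\rho_m$, and $c\ge1$ is an integer with $\deg\rho_i\le c$ for all $i$. Let $L_{>c}$ be the span of the homogeneous elements of $L$ of degree $>c$, and let $\mf{r}_c$ be the restricted ideal generated by $\mf{r}$ and $L_{>c}$. We set
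\[
\mf{n}=\Lres/\mf{r}_c,\qquad A=u(\mf{n})=T/(\rho_1,\ldots,\rho_m,L_{>c}).
\]
Note that $A$ and $u(\mf{g})$ agree in degrees $\le c$.

\begin{lemm}\label{reduced}
Assume that $\mf{g}\otimes\Fbar$ contains no homogeneous $w\ne0$ with $w^p=0$ and $p\deg w\le c$. Then $\mf{g}$ and $\mf{n}$ are reduced.
\end{lemm}
\begin{proof}
We work over $\Fbar$. Let $\mf{r}_*$ be one of $\mf{r},\mf{r}_c$, and let $w\in\Lres$ be homogeneous with $w^p\in\mf{r}_*$. If $p\deg w\le c$, then $w^p\in\mf{r}$, and $w\in\mf{r}$ by assumption. If $p\deg w>c$, write $w^p=w_1^p+s$ with $w_1\in\mf{r}_*$ as in \ref{ideal}. In degrees $>c$ all the elements spanning $\mf{s}$ lie in $L$. Hence $s\in L$, and \eqref{unique} gives $w=w_1\in\mf{r}_*$.
\end{proof}

\begin{lemm}\label{centre}
There are homogeneous central elements $z_1,\ldots,z_s\in\mf{n}$ such that the powers $z_i^{p^j}$, $j\ge 0$ form a basis of a restricted ideal $\mf{z}$ of finite codimension. Hence $Z=u(\mf{z})=\F_p[z_1,\ldots,z_s]$ is a central polynomial subring of $A$, and $A$ is free over $Z$ of rank $q=p^{\dim\mf{n}/\mf{z}}$.
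\end{lemm}
\begin{proof}
The algebra $\mf{n}$ is spanned by the images of the $e^{p^j}$, where $e$ runs through the finitely many elements of $\mc{E}$ of degree $\le c$. If $p^j\ge c$, then $[e^{p^j},X_i]\in L_{>c}$, so $e^{p^j}$ is central in $\mf{n}$. These central elements span a graded subspace $\mf{z}_0$ of finite codimension. It is a finitely generated module over the polynomial ring $\F_p[\phi]$, where $\phi$ acts as the $p$-th power map. As $\phi$ raises degrees, the torsion submodule of $\mf{z}_0$, which is finite, meets $\mf{z}=\phi^n\mf{z}_0$ trivially for large $n$. Thus $\mf{z}$ is a free $\F_p[\phi]$-module of finite codimension in $\mf{n}$. Homogeneous lifts $z_1,\ldots,z_s$ of a basis of $\mf{z}/\phi\mf{z}$ generate $\mf{z}$, by induction on degrees. Their number is the rank of $\mf{z}$, so they generate freely. The last assertion follows from (b).
\end{proof}

We need the following projectivity criterion, see \cite{FP} and \cite{SFB}, Prop.\ 7.6.

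\begin{theo}[Friedlander--Parshall]\label{fp}
Let $\mf{h}$ be a finite-dimensional restricted Lie algebra over $\Fbar$. A finite-dimensional $u(\mf{h})$-module is projective if and only if it is free over $\Fbar[w]/(w^p)$ for every $0\ne w\in\mf{h}$ with $w^p=0$.
\end{theo}

The next result is a Lie analog of Serre's theorem that a torsion-free pro-$p$-group has the same cohomological dimension as its open subgroups.

\begin{prop}\label{domain}
If $\mf{g}$ is reduced, then $A$ and $u(\mf{g})$ are domains.
\end{prop}
\begin{proof}
We extend scalars to $\Fbar$ without changing notation. By \ref{reduced}, $\mf{n}$ is reduced. We first show that every finitely generated graded $A$-module has a finite free resolution. Take a resolution by finitely generated graded free modules and let $P$ be its $s$-th syzygy. By Hilbert's syzygy theorem $P$ is free over $Z$. We claim that $\overline{P}=P/\mf{z}P$ is free over $u(\mf{h})$, where $\mf{h}=\mf{n}/\mf{z}$.

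Let $w\in\mf{n}\setminus\mf{z}$ with $z=w^p\in\mf{z}$. If $z=z_0^p$ for some $z_0\in\mf{z}$, then $(w-z_0)^p=0$ and $w=z_0$, which is excluded. So $z$, as a polynomial in $z_1,\ldots,z_s$, has a non-zero linear term, say in $z_1$. Let $P'$ be the localization of the free $\Fbar[z_1]$-module $P/(z_2,\ldots,z_s)P$ at the prime ideal $(z_1)$. On $P'$ the element $z=w^p$ acts as $z_1$ times a unit. Hence $w$ is injective on $P'$ and $\overline{P}=P'/w^pP'$. All quotients $w^iP'/w^{i+1}P'$ have the same dimension, which means that $\overline{P}$ is free over $\Fbar[w]/(w^p)$. By \ref{fp}, $\overline{P}$ is projective over the local ring $u(\mf{h})$, and the claim follows.

A minimal surjection from a graded free $A$-module onto $P$ therefore becomes an isomorphism modulo $\mf{z}$. Its source and target are then free $Z$-modules of the same rank, so it is an isomorphism, and $P$ is free over $A$.

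Consequently the $Z$-rank of every finitely generated graded $A$-module is divisible by $q=\rank_Z A$. Let $0\ne a\in A$ be homogeneous. Then $Aa\subseteq A$ has positive rank, hence rank $q$. The left annihilator of $a$ has rank $0$ and thus vanishes. So the graded ring $A$ is a domain. Since $c$ may be taken arbitrarily large, the same is true of $u(\mf{g})$.
\end{proof}

\section{A perturbation of the Zassenhaus filtration}

We fix an integer $c\ge1$ and put
\[
M=c^2+c,\qquad \omega(n)=Mn-\min(n,c)\quad(n\ge1).
\]
The function $\omega$ is strictly increasing and satisfies $(M-1)n\le\omega(n)<Mn$. Moreover
\begin{equation}\label{super}
\omega(n)+\omega(n')\le\omega(n+n'),\quad\text{with equality if and only if } n+n'\le c.
\end{equation}

\begin{defi}\quad
\begin{itemize}
\item[(i)] The \emph{weight} of a product $e_1\cdots e_l$ of elements of $\mc{E}$ is $\sum_i\omega(\deg e_i)$. Every $f\in\That$ is a unique, possibly infinite, linear combination of standard monomials. We let $v(f)$ be the least weight that occurs in it, and $v(0)=\infty$.
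\item[(ii)] An element of $T$ has \emph{length} $\le l$ if it is a linear combination of products of at most $l$ elements of $L$.
\end{itemize}
\end{defi}

A homogeneous element of degree $n$ has length $\le n$, and the commutator of two elements of lengths $\le l$ and $\le l'$ has length $\le l+l'-1$. We write $\gr_v$ for graded objects formed with respect to $v$. The class $\overline{f}\in\gr_v\That$ of an element $f\neq0$ is called its \emph{leading form}, to distinguish it from the initial form.

Let $L'$ be the direct product of the Lie algebra $L/L_{>c}$ and of the vector space $L_{>c}$, regarded as an abelian Lie algebra. We identify $L'$ with $L$ as a graded vector space.

\begin{lemm}\label{val}\quad
\begin{itemize}
\item[\rm (i)] The function $v$ is a valuation which defines the topology of $\That$, and
\[
T':=\gr_v\That=\mc{U}(L')=\mc{U}(L/L_{>c})\otimes\Sym(L_{>c}).
\]
\item[\rm (ii)] If $f\ne0$ is homogeneous of degree $n\ge1$, then $(M-1)n\le v(f)\le\omega(n)$. If $f\in L$ or $n\le c$, then $v(f)=\omega(n)$.
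\item[\rm (iii)] If $f$ is homogeneous of degree $n$ and has length $\le l$, then $v(f)\ge Mn-cl$.
\end{itemize}
\end{lemm}
\begin{proof}
Statement (ii) follows from \eqref{super} and the bounds for $\omega$, and it implies the assertion on the topology. A product of elements of $\mc{E}$ is brought into standard form by repeatedly replacing $e'e$ with $ee'+[e',e]$. By \eqref{super} this never lowers the weight. Hence $v(ff')\ge v(f)+v(f')$, which also gives (iii). Again by \eqref{super}, the leading forms of the elements of $\mc{E}$ satisfy the commutation relations of $L'$. The resulting homomorphism $\mc{U}(L')\to\gr_v\That$ maps a basis to a basis. Finally $v$ is a valuation because $\mc{U}(L')$ is a domain.
\end{proof}

The algebra $T'$ is graded both by weight and by degree. The filtration is compatible with the coproduct $\Delta:\That\to\That\cotimes\That$ induced by the diagonal map of $F$:

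\begin{lemm}\label{hopf}
Endow $\That\cotimes\That$ with the tensor product filtration. Then $v(\Delta f)\ge v(f)$ for all $f\in\That$, and the induced map $T'\to T'\otimes T'$ sends every $e\in L'$ to $e\otimes1+1\otimes e$.
\end{lemm}
\begin{proof}
The algebra $\That\cotimes\That$ is the completion of $\mc{U}(L\times L)$. Its filtration is defined by the same rule as that of $\That$, and \ref{val}(iii) holds for it. Let $e$ be an iterated commutator of degree $n$ in the $X_i$. We substitute
\[
\Delta X_i=(X_i\otimes1+1\otimes X_i)+X_i\otimes X_i
\]
and expand. Choosing the first summand in every entry gives $e\otimes1+1\otimes e$. Choosing $X_i\otimes X_i$, which has length $2$, in exactly $j\ge1$ entries gives a homogeneous term of degree $\ge n+j$ and length $\le j+1$. Since $M\ge2c$, its valuation is at least $M(n+j)-c(j+1)\ge Mn>\omega(n)$. By linearity, $v(\Delta e-e\otimes1-1\otimes e)>v(e)$ for all $e\in\mc{E}$. Both assertions follow, as $\Delta$ is a continuous ring homomorphism.
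\end{proof}

For $G=F/R$ we give $\Omega_G=\That/J$ the quotient filtration. It consists of open ideals with intersection zero.

\begin{theo}\label{structure}
Assume that $\gr^\tau G=\Lres/\mf{r}$, where $\mf{r}$ is generated by non-zero homogeneous elements $\rho_1,\ldots,\rho_m$ of degree $\le c$. Let $\mf{s}$ be as in \ref{ideal}, let $A$ be as in section 3 and put $Y=L_{>c}/\mf{s}_{>c}$. Then
\[
\gr_v\Omega_G=A\otimes\Sym(Y).
\]
\end{theo}
\begin{proof}
Recall that $\mf{a}\subseteq T$ is the ideal of initial forms of $J$, and note that $\mf{s}_{>c}\subseteq L$. We call a homogeneous element $0\ne a\in T$ of degree $n$ \emph{liftable} if there is $\tilde{a}\in J$ such that $\tilde{a}-a$ has only terms of degree $>n$ and $v(\tilde{a}-a)>v(a)$. Since $v$ is a valuation, the following holds:
\begin{itemize}
\item[(I)] If $a$ is liftable and $t\ne0$ is homogeneous, then $ta$ is liftable.
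\item[(II)] If $0\neq a=\sum_i a_i$, where the $a_i$ are liftable of the same degree and $v(a_i)\ge v(a)$, then $a$ is liftable.
\end{itemize}
Let $\mf{b}\subseteq T'$ be the ideal generated by the leading forms of the homogeneous elements of $\mf{s}$.

\smallskip
\emph{Step 1: The non-zero homogeneous elements of $\mf{s}$ are liftable.} Choose $f_i\in J$ with initial form $\rho_i$ and write $f_i=\rho_i+\sum_{j\ge1}f_{ij}$, where $f_{ij}$ is homogeneous of degree $\deg\rho_i+j$. Then $f_{ij}$ has length $\le c+j$. Let $\delta$ be a product of operators $\ad(X_h)$ which raises degrees by $n-\deg\rho_i$. Then $\delta f_i\in J$. The crucial point is that $\delta$ does not increase lengths, however large $n$ may be. So \ref{val}(iii) gives
\[
v(\delta f_{ij})\ge M(n+j)-c(c+j)=Mn+c^2(j-1)\ge Mn.
\]
By linearity, each $0\neq s\in\mf{s}$ of degree $n$ is the initial form of some $\tilde{s}\in J$ with $v(\tilde{s}-s)\ge Mn>\omega(n)\ge v(s)$.

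\smallskip
\emph{Step 2: Every homogeneous $0\neq a\in\mf{r}$ is liftable, and $\overline{a}\in\mf{b}$.} We use induction on $n=\deg a$. Write $a=w^p+s$ as in \ref{ideal}. Either $n\le c$ or $s\in L$, so \ref{val}(ii) shows that $v(s)\ge\omega(n)\ge v(a)$. It follows that $v(w^p)\ge v(a)$ as well. If $w\ne0$, then $w^p$ is liftable by induction and (I), and its leading form $\overline{w}^{\,p}$ lies in $\mf{b}$. By Step 1 and (II), $a$ is liftable. Its leading form is the sum of the leading forms of those among $w^p,s$ whose valuation is $v(a)$, so it lies in $\mf{b}$.

\smallskip
\emph{Step 3: Every homogeneous $0\ne a\in\mf{a}$ is liftable, and the leading forms of these elements span $\mf{b}$.} Let $\mf{a}'$, $\mf{r}'$ and $\Lres'$ be the subspaces of $T'$ spanned by the leading forms of the homogeneous elements of $\mf{a}$, $\mf{r}$ and $\Lres$. In each degree they have the same dimensions as $\mf{a}$, $\mf{r}$ and $\Lres$. The space $\mf{a}'$ is an ideal, and by Step 2
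\begin{equation}\label{chain}
T'\mf{r}'\subseteq\mf{b}\subseteq\mf{a}'.
\end{equation}
The basis elements $e^{p^j}$ of $\Lres$ are standard monomials. Hence $\Lres'$ is spanned by the $\overline{e}^{\,p^j}$, and $T'=u(\Lres')$ by (a). Extend a homogeneous basis of $\mf{r}'$ to one of $\Lres'$, and order it so that the elements of $\mf{r}'$ come last. By (b), $T'/T'\mf{r}'$ is spanned by the ordered monomials with exponents $<p$ in the remaining basis elements. So in each degree its dimension is at most that of $u(\Lres/\mf{r})$. By \ref{quillen} the latter is the dimension of $T/\mf{a}$, and hence of $T'/\mf{a}'$. Thus both inclusions in \eqref{chain} are equalities.

Now let $0\ne a\in\mf{a}$ be homogeneous of degree $n$. Since $\overline{a}\in T'\mf{r}'$, we can write $a=\sum_i t_ia_i+a'$ with homogeneous $t_i\in T$, $a_i\in\mf{r}$ and $a'\in\mf{a}$, where all terms have degree $n$ and $v(t_ia_i)=v(a)<v(a')$. The values of $v$ on non-zero elements of degree $n$ are bounded. So descending induction on $v(a)$, together with Step 2, (I) and (II), shows that $a$ is liftable.

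\smallskip
\emph{Step 4: We have $\gr_vJ=\mf{b}$.} By Step 3, $\mf{b}\subseteq\gr_vJ$. Conversely, let $0\ne f\in J$. Successively subtracting lifts of initial forms, we obtain a convergent expansion $f=\sum_n\tilde{a}_n$. Here $n$ runs through a set of positive integers, $a_n\in\mf{a}$ is non-zero and homogeneous of degree $n$, and $v(\tilde{a}_n-a_n)>v(a_n)$. Let $\nu=\min_nv(a_n)$. Different $a_n$ involve different standard monomials, so $v(\sum_n a_n)=\nu$, whereas $v(f-\sum_n a_n)>\nu$. Hence $\overline{f}$ is the sum of the finitely many $\overline{a}_n$ with $v(a_n)=\nu$, and it lies in $\mf{b}$.

\smallskip
It remains to compute $T'/\mf{b}$. The leading forms of the elements of $\mf{s}$ of degree $\le c$ are their images in $\mc{U}(L/L_{>c})=T/(L_{>c})$, and there they generate the same ideal as $\rho_1,\ldots,\rho_m$. The other leading forms span the subspace $\mf{s}_{>c}$ of $L_{>c}\subseteq\Sym(L_{>c})$. Hence $T'/\mf{b}=A\otimes\Sym(Y)$.
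\end{proof}

In the situation of \ref{structure} we write from now on
\[
B=\gr_v\Omega_G=A\otimes\Sym(Y),\qquad C=Z\otimes\Sym(Y).
\]
By \ref{centre}, $C$ is a central polynomial subring of $B$, and $B$ is free of rank $q$ over $C$. As \emph{variables} of $C$ we take $z_1,\ldots,z_s$ and a homogeneous basis of $Y$. They are homogeneous of positive weight and are images of primitive elements of $T'$.

A theorem of Cohn (\cite{Co}, Th.\ 2.6.5, see also \cite{Li}) states the following: a ring with a $\Z$-valued valuation whose graded ring is an Ore domain embeds into a skew field, to which the valuation extends with values in $\Z$.

\begin{coro}\label{skew}
Let $G$ be admissible. Then $B$ is an Ore domain, and $\Omega_G$ embeds into a skew field $D$ with a valuation $v:D\to\Z\cup\{\infty\}$ which is positive on $I_G$.
\end{coro}
\begin{proof}
By \ref{domain}, $B$ is a domain, so the filtration of $\Omega_G$ is given by a valuation. Inverting the non-zero elements of $C$ turns $B$ into a finite-dimensional domain over a field, i.e.\ into a skew field. Hence $B$ is an Ore domain, and Cohn's theorem applies.
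\end{proof}

\section{Coinvariants and the Atiyah conjecture}

We keep the assumptions of \ref{structure} and denote the filtration of $\Omega=\Omega_G$ by $(\Omega_n)_{n\in\Z}$, where $\Omega_n=\Omega$ for $n\le0$. Let $E$ be a finitely generated compact $\Omega$-module. By a \emph{filtration} of $E$ we mean a descending chain $(E_n)_{n\in\Z}$ of closed submodules with $\Omega_iE_n\subseteq E_{n+i}$, with $E_n=E$ for small $n$ and with $\bigcap_nE_n=0$. It is \emph{good} if
\[
E_n=\sum_{i=1}^g\Omega_{n-n_i}\,\xi_i\quad\text{for all }n
\]
with suitable $\xi_1,\ldots,\xi_g\in E$ and $n_1,\ldots,n_g\in\Z$. In this case $\gr E$ is generated over $B$ by $g$ elements. Conversely, if $\gr E$ is generated by the classes of $\xi_i\in E_{n_i}$, $1\le i\le g$, then $E_n=\sum_i\Omega_{n-n_i}\xi_i+E_{n'}$ for all $n'\ge n$, and the filtration is good by compactness.

The next lemma is proved by the familiar argument from the theory of characteristic cycles, which needs no Noetherian hypothesis.

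\begin{lemm}\label{indep}
The number
\[
\mu(E)=\frac1q\,\rank_C\gr E
\]
is the same for all good filtrations of $E$. It is at most the minimal number of generators of $E$.
\end{lemm}
\begin{proof}
For two good filtrations $(E_n)$ and $(E'_n)$ there is $a\ge0$ with $E_{n+a}\subseteq E'_n\subseteq E_{n-a}$ for all $n$. The filtration $E^{(j)}_n=E_n+E'_{n+j}$ equals $(E_n)$ for $j\ge a$ and is a shift of $(E'_n)$ for $j\le-a$. So it suffices to compare $P_n=E^{(j)}_n$ and $Q_n=E^{(j+1)}_n$. We have $P_{n+1}\subseteq Q_n\subseteq P_n$. Hence each of the two graded modules is an extension of the $B$-modules $\bigoplus_nP_n/Q_n$ and $\bigoplus_nQ_n/P_{n+1}$, taken in one order or the other, and their ranks agree. The second assertion is clear.
\end{proof}

We show that $\dim_GE=\mu(E)$ by proving two inequalities. Both use the coproduct.

\begin{prop}\label{lower}
For every open normal subgroup $U\subseteq G$ we have
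\[
\dim_{\F_p}E_U\ge(G:U)\,\mu(E).
\]
\end{prop}
\begin{proof}
Give $V=\F_p[G/U]$ the quotient filtration and $E$ a good filtration. Let $G$ act diagonally on $V\otimes E$. By \ref{hopf}, the subspaces $\sum_iV_i\otimes E_{n-i}$ form a filtration of this $\Omega$-module, and $e\in L'$ acts on its graded module $\gr V\otimes\gr E$ as $e\otimes1+1\otimes e$. The subspaces $(\gr V)_{\ge i}\otimes\gr E$ are therefore $B$-submodules. On their successive quotients $e$ acts as $1\otimes e$. Thus $\gr(V\otimes E)$ is an iterated extension of $(G:U)$ copies of $\gr E$. In particular it is finitely generated, the filtration is good, and
\[
\mu(V\otimes E)=(G:U)\,\mu(E).
\]
On the other hand, the minimal number of generators of $V\otimes E$ is the dimension of $(V\otimes E)_G\cong E_U$. Now apply \ref{indep}.
\end{proof}

\begin{prop}\label{upper}
We have $\dim_GE\le\mu(E)$.
\end{prop}
\begin{proof}
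Let $W=\gr E$ for a good filtration. The $C$-module $W$ is generated by finitely many, say $g$, elements. It contains a free submodule $W_0$ of rank $q\mu(E)$ such that $fW\subseteq W_0$ for some $0\neq f\in C$. Let $t_1,\ldots,t_l$ be the variables occurring in $f$, and let $\delta$ be the total degree of $f$ as a polynomial in them. For a power $Q$ of $p$, let $\mc{Q}$ be the set consisting of $t_1^Q,\ldots,t_l^Q$ and of all other variables of $C$, and let $\mf{q}\subseteq C$ be the ideal generated by $\mc{Q}$.

Then $C/\mf{q}$ has dimension $Q^l$. The ring $C/(\mf{q},f)$ is spanned by those monomials in $t_1,\ldots,t_l$ with exponents $<Q$ which are not divisible by the lexicographically largest monomial of $f$. Their number is at most $\delta Q^{l-1}$. Therefore
\begin{equation}\label{count}
\dim B/\mf{q}B=qQ^l,\qquad\dim W/\mf{q}W\le q\mu(E)Q^l+g\delta Q^{l-1}.
\end{equation}

For an open normal subgroup $U$ let $B_U=\gr_v\F_p[G/U]=B/\mf{k}_U$. The graded ideal $\mf{q}B$ has finite codimension, so it contains everything of weight $\ge n$ for some $n$. Choose $U$ so small that $U-1\subseteq\Omega_n$. Then $\mf{k}_U\subseteq\mf{q}B$.

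By \ref{hopf}, $B_U$ is a connected graded Hopf algebra of dimension $(G:U)$ and a Hopf quotient of $T'$. The images of the elements of $\mc{Q}$ are central and primitive, so they generate a graded Hopf subalgebra $C_U\subseteq B_U$, which is a local ring. A connected graded Hopf algebra is free over each graded Hopf subalgebra (\cite{MM}, Th.\ 4.4, applied after doubling the grading). Hence
\[
(G:U)=\dim C_U\cdot\dim B/\mf{q}B.
\]
With respect to the quotient filtration, $\gr E_U$ is a quotient of $W/\mf{k}_UW$. Nakayama's lemma over $C_U$ gives
\[
\dim E_U\le\dim W/\mf{k}_UW\le\dim C_U\cdot\dim W/\mf{q}W.
\]
Dividing and using \eqref{count}, we obtain
\[
\dim_GE\le\frac{\dim E_U}{(G:U)}\le\mu(E)+\frac{g\delta}{qQ}.
\]
Since $Q$ was arbitrary, the claim follows.
\end{proof}

This brings us to the main result.

\begin{theo}\label{main}
Let $G$ be a finitely generated pro-$p$-group such that $\gr^\tau G$ is finitely presented for some choice of generators and weights.
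\begin{itemize}
\item[\rm (i)] There is a power $q$ of $p$ such that $\dim_HE\in\frac1q\Z$ for every closed subgroup $H\subseteq G$ and every finitely generated compact $\Omega_H$-module $E$.
\item[\rm (ii)] If $G$ is admissible, in particular if $G$ is mild, then all these numbers are integers.
\end{itemize}
\end{theo}
\begin{proof}
First let $H=G$. By \ref{lower} and \ref{upper} we have $\dim_GE=\mu(E)\in\frac1q\Z$. In case (ii) we use generators and weights for which $\gr^\tau G$ is also reduced. If $K$ is the field of fractions of $C$, then $K\otimes_CB$ is a skew field of dimension $q$ over $K$, by \ref{skew}. The number $\mu(E)$ is the dimension of $K\otimes_C\gr E$ over this skew field, so it is an integer.

For arbitrary $H$ put $E'=\Omega_G\cotimes_{\Omega_H}E$. Then $\dim E'_U=(G:HU)\dim E_{H\cap U}$ for all open normal $U\subseteq G$. The groups $H\cap U$ are cofinal among the open normal subgroups of $H$, so $\dim_HE=\dim_GE'$. Finally, mild groups are admissible by \ref{mildadm}.
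\end{proof}

\begin{coro}\label{gradient}
Let $H\ne1$ be a finitely generated closed subgroup of an admissible pro-$p$-group. Then the rank gradient $\lim_U(h^1(U)-1)/(H:U)$, taken over the open normal subgroups of $H$, is an integer. If $H$ is not free, it is at most $h^1(H)-2$.
\end{coro}
\begin{proof}
The exact sequence $0\to H_1(U,\F_p)\to(I_H)_U\to\F_p[H/U]\to\F_p\to0$ shows that the rank gradient is $\dim_HI_H-1$. If $H$ is not free, then $I_H$ is a quotient of $\Omega_H^{h^1(H)}$ by a non-zero closed submodule. This submodule has non-zero image in some $\F_p[H/U]^{h^1(H)}$, so $\dim_HI_H<h^1(H)$.
\end{proof}

We turn to number fields. For a finite set $S$ of places of a number field $k$ and a finite extension $k'|k$, let $G_S(k')(p)$ be the Galois group of the maximal pro-$p$-extension of $k'$ unramified outside the places above $S$. For $S=\varnothing$, its generator rank is the $p$-rank of the class group of $k'$. The growth of these ranks in tame towers is studied in \cite{HM}.

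\begin{coro}\label{arith}
Let $k_\infty|k$ be a finitely ramified Galois extension whose group $G$ is an admissible pro-$p$-group, and let $S$ be any finite set of places of $k$. As $k'$ runs through the finite Galois subextensions of $k_\infty|k$, the quotient
\[
\frac{h^1(G_S(k')(p))-1}{[k':k]}
\]
converges to an integer.
\end{coro}
\begin{proof}
Choose a finite set $\Sigma\supsetneq S$ containing all places which ramify in $k_\infty$. The group $\mc{G}=G_\Sigma(k)(p)$ is finitely generated and maps onto $G$. For $\mf{p}\in\Sigma\setminus S$ let $\mc{T}_\mf{p}\subseteq\mc{G}$ be an inertia group, which for archimedean $\mf{p}$ means a decomposition group. The exact sequence
\[
0\longrightarrow E\longrightarrow\bigoplus_{\mf{p}\in\Sigma\setminus S}\F_p\llbracket\mc{G}/\mc{T}_\mf{p}\rrbracket\longrightarrow\F_p\longrightarrow0
\]
defines a finitely generated compact $\Omega_\mc{G}$-module $E$. Let $\mc{H}=G_\Sigma(k')(p)\subseteq\mc{G}$. By Shapiro's lemma, the image in $H_1(\mc{H},\F_p)$ of the first homology group of the middle term is generated by the inertia groups above $\Sigma\setminus S$. So the homology sequence yields
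\[
h^1(G_S(k')(p))-1=\dim E_\mc{H}-\sum_{\mf{p}\in\Sigma\setminus S}\frac{[k':k]}{e_\mf{p}(k'|k)},
\]
where $e_\mf{p}$ is the ramification index. We divide by $[k':k]$. The first term on the right then converges to an integer by \ref{main}, applied to the coinvariants of $E$ under the kernel of $\mc{G}\to G$. Since $\Omega_G$ is a domain, $G$ is torsion-free. Hence each $e_\mf{p}(k'|k)$ is either always $1$ or tends to infinity.
\end{proof}

\begin{exam}
The results of this section apply to the mild groups $G_S(p)$ of \cite{La2} and \cite{FHL}, to the pro-$2$-groups with Zassenhaus invariant $3$ of \cite{Ga}, Ex.\ 4.11, and to the mild $p$-class tower groups of \cite{Vo}. More generally, they apply to every group satisfying the Massey product criterion \cite{Ga}, Th.\ 4.9.
\end{exam}

\section{Coherence of one-relator pro-$p$-groups}

Throughout this section $G=F/(r)$ with $1\ne r\in F^p[F,F]$. The \emph{inner rank} of a matrix over a ring is the least $n$ such that it is the product of a matrix with $n$ columns and a matrix with $n$ rows. A non-zero ring is a \emph{Sylvester domain} if the following holds: whenever $\Phi'\Phi=0$ and $\Phi$ has $b$ rows, the inner ranks of $\Phi'$ and $\Phi$ add up to at most $b$. Such a ring has a universal skew field of fractions, over which the rank of each matrix is its inner rank \cite{DS}.

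We use the following facts on compact modules, for which we refer to \cite{Br} and \cite{NSW}, Ch.\ V. The category of compact $\Omega_G$-modules has global dimension $\cd G$, and its projective objects are the products of copies of $\Omega_G$. For a discrete module $\Theta$, the functors $\Ext^i(\cdot,\Theta)$ turn inverse limits into direct limits, and $\Ext^i(V,\Theta)=H^i(G,\Hom(V,\Theta))$ if $V$ is finite. The Fox derivatives of $g\in F$ are defined by $g-1=\sum_j\partial_j(g)(x_j-1)$. For any quotient $\Gamma=F/N$ they give an exact sequence
\begin{equation}\label{fox}
0\longrightarrow N/N^p[N,N]\longrightarrow\Omega_\Gamma^d\longrightarrow\Omega_\Gamma\longrightarrow\F_p\longrightarrow0.
\end{equation}

The idea of deriving coherence from a skew field of weak dimension one over the group algebra is taken from \cite{JL}. In the pro-$p$ setting a valuation allows us to replace the skew field by a discrete module. For solvable quotients $F/N$, a condition like the following one was used by N.\ Romanovskii \cite{Ro} to prove that $\cd G=2$.

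\begin{theo}\label{coherent}
Assume that there is a closed normal subgroup $N\subseteq F$ such that $\Gamma=F/N$ is admissible and $r\in N\setminus N^p[N,N]$. This holds with $N=(r)$ if $G$ is mild. Then:
\begin{itemize}
\item[\rm (i)] $\cd G=2$.
\item[\rm (ii)] $\Omega_G$ is a left and right coherent Sylvester domain.
\item[\rm (iii)] $h^2(H)\le h^1(H)-1$ for every finitely generated closed subgroup $H\ne1$ of $G$.
\end{itemize}
\end{theo}
\begin{proof}
For $N=(r)$, the element $r$ generates the non-zero $\Omega_G$-module $N/N^p[N,N]$. Together with \ref{mildadm} this justifies the remark on mild groups.

In general $\Gamma\ne1$, because $r\in F^p[F,F]$. Embed $\Omega_\Gamma$ into a valued skew field $D$ as in \ref{skew}, and let $O\neq D$ be the valuation ring. The projection $G\to\Gamma$ gives a homomorphism $\Omega=\Omega_G\to O$. We write $\rank_D$ for the rank over $D$ of the image of a matrix over $\Omega$. Consider the left $O$-module
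\[
\Theta=D/O\neq0.
\]
Each of its elements is killed by a power of $I_G$, so $\Theta$ is a discrete $\Omega$-module. Every non-zero element of $O$ acts surjectively on it.

Let $\partial=(\partial_1(r),\ldots,\partial_d(r))\in\Omega^d$. By \eqref{fox} for $\Gamma$, the image of $\partial$ in $O^d$ is non-zero. Hence the map $\partial:W^d\to W$ is surjective for $W=\Theta$. If $V$ is a finite $\Omega$-module, then $W=\Hom(V,\Theta)$ is an iterated extension of copies of $\Theta$, so $\partial:W^d\to W$ is again surjective.

Suppose that $a\in\Omega$ satisfies $a\partial=0$. Then $a$ annihilates $\Hom(V,\Theta)$. Since $\Theta$ contains the trivial module $\F_p$, it annihilates the dual of every finite module $V$, and thus $a=0$. By \eqref{fox} for $G$, we obtain a free resolution
\[
0\longrightarrow\Omega\stackrel{\partial}{\longrightarrow}\Omega^d\longrightarrow\Omega\longrightarrow\F_p\longrightarrow0.
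\]
As $h^2(G)=1$, this proves (i). It also shows that $H^2(G,\Hom(V,\Theta))=0$ for all finite $V$. Passing to the limit, we get
\begin{equation}\label{ext}
\Ext^2(E,\Theta)=0\quad\text{for every compact $\Omega$-module $E$.}
\end{equation}

Next we prove the following claim.
\begin{itemize}
\item[$(*)$] The left kernel $P$ of a $b\times a$ matrix $\Phi$ over $\Omega$ is free of finite rank $n\le b-\rank_D\Phi$. If the rows of $\Psi$ form a basis of $P$, then $\rank_D\Psi=n$.
\end{itemize}
Consider the exact sequence $0\to P\to\Omega^b\to\Omega^a\to E\to0$ defined by $\Phi$. By (i), $P$ is a product of copies of $\Omega$. By \eqref{ext}, every continuous homomorphism $P\to\Theta$ extends to $\Omega^b$. Choose finitely many, say $n$, factors of $P$, and let $\Psi$ be the $n\times b$ matrix whose rows are their generators. Then $\Psi:\Theta^b\to\Theta^n$ is surjective. If $\rank_D\Psi<n$, there is a row $0\ne y\in O^n$ with $y\Psi=0$. Then $y:\Theta^n\to\Theta$ is both zero and surjective, which is absurd. So $\rank_D\Psi=n$, and $\Psi\Phi=0$ gives $n\le b-\rank_D\Phi$. This bounds the number of factors of $P$ and proves $(*)$.

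The analog of $(*)$ for right kernels holds with the same $D$. To see this, regard $\Theta$ as a right module and use the right Fox derivatives of $r$. They do not all vanish in $\Omega_\Gamma$, by the right-handed version of \eqref{fox}. In particular, $\Omega$ is left and right coherent.

Now suppose that $\Phi'\Phi=0$, and let $\Psi$ and $n$ be as in $(*)$. The rows of $\Phi'$ lie in $P$, so $\Phi'$ has inner rank $\le n$. The columns of $\Phi$ lie in the right kernel of $\Psi$, which is free of rank at most $b-\rank_D\Psi=b-n$. So $\Phi$ has inner rank $\le b-n$. This proves (ii).

Finally, let $g_1,\ldots,g_b$ be a minimal system of generators of $H$, and let $\Phi\neq0$ be the column with entries $g_i-1$. By \eqref{fox} for $H$, the left kernel $P_H$ of $\Phi$ over $\Omega_H$ is the relation module of $H$, whose $H$-coinvariants are dual to $H^2(H,\F_p)$. The functor $\Omega_G\cotimes_{\Omega_H}(\cdot)$ is exact, so the left kernel of $\Phi$ over $\Omega_G$ is $P=\Omega_G\cotimes_{\Omega_H}P_H$. Taking $G$-coinvariants, we see that the rank $n$ of $P$ equals $h^2(H)$. The matrix $\Psi$ has inner rank $n$ because $\rank_D\Psi=n$, and $\Phi$ has inner rank $1$. Since $\Psi\Phi=0$, (ii) gives $n+1\le b$.
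\end{proof}

The results of section 3 also show which relators give mild presentations. The strong freeness in the next theorem is closely related to W.\ Dicks' analysis of graded one-relator algebras \cite{Di}, which we do not use.

\begin{theo}\label{nonpower}
Assume that for some basis of $F$ and some weights $\tau$ the initial form $\rho$ of $r$ is not a $p$-th power in $\gr^\tau F$. Then $G$ is mild. Hence the conclusions of \ref{main}{\rm (ii)} and \ref{coherent} hold for $G$.
\end{theo}
\begin{proof}
By \eqref{unique} we have $\rho=w_0^p+s$ with $0\ne s\in L$. We apply \ref{reduced} to $\mf{g}=\Lres/(\rho)$ and $c=\deg\rho$. Let $w\in\Lres\otimes\Fbar$ be homogeneous with $p\deg w\le c$, and suppose that $w^p$ vanishes in $\mf{g}\otimes\Fbar$. Then $w^p=\alpha\rho$ for some $\alpha\in\Fbar$. The uniqueness in \eqref{unique} forces $\alpha s=0$, so $\alpha=0$ and $w=0$. Thus $\mf{g}$ is reduced, and by \ref{domain} the ring $u(\mf{g})=T/\mc{R}$ is a domain, where $\mc{R}=T\rho T$.

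Write $\rho=\sum_jt_jX_j$. Some $t_j$ is non-zero, and it remains so in $T/\mc{R}$ because its degree is less than $\deg\rho$. The module $\mc{R}/\mc{R}T^+$ is the submodule of $T^+/\mc{R}T^+\cong(T/\mc{R})^d$ generated by $(t_1,\ldots,t_d)$. It is therefore free over the image of $\rho$, i.e.\ $\rho$ is strongly free.
\end{proof}

\begin{coro}\quad
\begin{itemize}
\item[\rm (i)] Suppose that the Zassenhaus invariant of $G$, i.e.\ the degree of the initial form of $r$ for $\tau=(1,\ldots,1)$, is prime to $p$. Then $G$ is coherent and satisfies the Atiyah conjecture.
\item[\rm (ii)] Suppose that $\cd G>2$ or that $G$ is not coherent. Then for every basis of $F$ and all weights $\tau$ there is $y\in F$ with $r\equiv y^p\bmod F_{(\tau,n+1)}$, where $n$ is the degree of the initial form of $r$.
\end{itemize}
\end{coro}
\begin{proof}
The degree of a homogeneous $p$-th power is divisible by $p$, and every non-zero homogeneous element of $\Lres$ is the initial form of some $y\in F$. So both statements follow from \ref{nonpower}.
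\end{proof}

\begin{rema}\label{limit}
Theorem \ref{coherent} cannot by itself answer the question of Serre and Gildenhuys. Let $N_1$ be the closed normal subgroup generated by $x_1$, and let $r=x_1^pr'$, where $r'$ lies in the $(p+1)$-th term of the lower central series of $N_1$. Let $\Gamma=F/N$ be an admissible quotient of $G$, and suppose that $x_1\ne1$ in $\Gamma$. Put $\nu=v(x_1-1)$, computed in $\Omega_\Gamma$. Then $v(x_1^p-1)=p\nu$ and $v(r'-1)\ge(p+1)\nu$, which contradicts $r=1$. Hence $N_1\subseteq N$ and $r\in N^p[N,N]$, so the hypothesis of \ref{coherent} fails for every $N$.
\end{rema}

\end{document}
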